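# Torsion of abelian varieties and root discriminants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an abelian variety of dimension $g$ over a number field $K$. We bound the torsion of $A$ over a finite extension $L$ in terms of the root discriminant of $L$ alone, with no dependence on the degree, and we determine the optimal exponents. The exponent is $2g$ for the number of torsion points. For the order of a torsion point, or of a division point, it is given by the action of the centre of the endomorphism algebra on the tangent space. It follows that over any algebraic field of bounded root discriminant, Galois or not, the group of points of $A$ is the direct sum of a finite group and a free abelian group.

## 1. Introduction and results

Let $A$ be an abelian variety of dimension $g\ge1$ over a number field $K$. By the Mordell–Weil theorem, $A(L)_{\rm tors}$ is finite for every finite extension $L/K$, and one would like to know how it grows with $L$. The usual measure of $L$ is its degree. Throughout, constants implied by $\ll$ may depend on $A/K$ but not on $L$.

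**Theorem 1.1 (Masser [Ma]).** *We have $|A(L)_{\rm tors}|\ll\big([L:\mathbb Q]\log(2[L:\mathbb Q])\big)^g$.*

Le Fourn, Lombardo and Zywina [LLZ] have expressed the best exponent of the degree in terms of the $\ell$-adic monodromy groups of $A$. Here we measure $L$ instead by its root discriminant
$$\operatorname{rd}(L)=|\operatorname{disc}L|^{1/[L:\mathbb Q]}.$$
It is constant in a class field tower, where bounds in terms of the degree give no finiteness.

**Definition 1.2.** Write $\exp H$ for the exponent of a finite abelian group $H$. With $L$ running over the finite extensions of $K$, put
$$\delta(A)=\inf\{x>0:\ |A(L)_{\rm tors}|\ll\operatorname{rd}(L)^x\},\qquad \delta_1(A)=\inf\{x>0:\ \exp A(L)_{\rm tors}\ll\operatorname{rd}(L)^x\}.$$

**Definition 1.3.** Let $A_1,\dots,A_t$ be the simple factors of $A$ over $\overline K$. Let $Z_i$ be the centre of $\operatorname{End}(A_i)\otimes\mathbb Q$, and let $m_i$ be the number of embeddings $Z_i\to\overline K$ that occur in $\operatorname{Lie}(A_i)$. Put
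$$\beta(A)=\max_i\frac{[Z_i:\mathbb Q]}{m_i}.$$

Of two complex conjugate embeddings at least one occurs, so $1\le\beta(A)\le2$. We have $\beta(A)=1$ if all the $Z_i$ are totally real, and $\beta(A)=2$ if some factor has complex multiplication. A quartic CM centre with signatures $(1,1)$ and $(2,0)$ gives $4/3$.

**Question 1.4.** Are $\delta(A)$ and $\delta_1(A)$ finite, and what are their values?

Lower bounds follow from Fontaine's estimate for the discriminant of a division field.

**Proposition 1.5.** *We have $\delta(A)\ge2g$ and $\delta_1(A)\ge\beta(A)$.*

Our two main results show that both are equalities, for every abelian variety.

**Theorem 1.6.** *If $H\subset A(L)_{\rm tors}$ is generated by $s$ elements, then*
$$|H|\ll\operatorname{rd}(L)^{2\min(s,g)}\big(\log(3\operatorname{rd}(L))\big)^{2g}.$$
*In particular $\delta(A)=2g$.*

**Theorem 1.7.** *Let $\varepsilon>0$. If $P\in A(L)$ has finite order $N$ modulo $A(K)$, then*
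$$N\ll_\varepsilon\operatorname{rd}(L)^{\beta(A)+\varepsilon}.$$
*In particular $\delta_1(A)=\beta(A)$.*

An algebraic extension of $\mathbb Q$ has *bounded root discriminant* if $\operatorname{rd}$ is bounded on its finite subextensions.

**Corollary 1.8.** *If $\mathcal F\supset K$ has bounded root discriminant, then $A(\mathcal F)$ is the direct sum of a finite group and a free abelian group.*

I have not found Question 1.4 in print, and I know of no earlier bound for the torsion of a general abelian variety in terms of $\operatorname{rd}(L)$. The closest results are the following. Ozeki and Taguchi [OT] obtain finiteness, one prime at a time, over *Galois* extensions with bounded ramification breaks. For elliptic curves, Lozano-Robledo [LR] bounds torsion of prime power order by the *largest* ramification index above the prime. Heights in fields of bounded root discriminant are studied by Jha and Thangadurai [JT], following a question of Ellenberg.

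The difficulty is that $\log\operatorname{rd}(L)$ is an average over the places of $L$, so finding one highly ramified place is not enough. Nor can one pass to the normal closure: by [JT, Theorem E], the normal closure of a field of bounded root discriminant may contain $3^{1/3^j}$ for every $j$.

We attach to each finite subgroup $H$ a number $\Lambda(H)$, which measures the Kähler differentials produced by its points. It is bounded above in terms of the root discriminant. It is also submodular and Galois invariant, so a lower bound need only be proved for Galois-stable subgroups, where it follows from Faltings' isogeny formula.

The local construction is due to Fontaine [Fo1]. The passage to stable subgroups is the descent argument for Harder–Narasimhan filtrations, as used by Faltings and Wüstholz [FW] and, for finite flat group schemes, by Fargues [Far]. Kisin and Mocz [KM] have used the position of Galois conjugates of a subgroup relative to the Hodge–Tate filtration to study heights in isogeny classes.

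Our constants depend on $A$. We prove no uniformity in $A$, and we do not determine the best power of the logarithm in Theorem 1.6.

Section 2 collects the known results that we use and makes some reductions. Section 3 proves Proposition 1.5. Sections 4 and 5 contain the local and the Galois preliminaries. The two theorems are proved in Sections 6 and 7.

## 2. Reminders and some reductions

### 2.1. Root discriminants

Give $G=\operatorname{Gal}(\overline K/K)$ its Haar probability measure. For each finite place $v$ of $K$, of residue characteristic $\ell=\ell_v$, fix an embedding $\overline K\subset\overline K_v$. Normalise the valuation by $\operatorname{val}(\ell)=1$, and put $|x|=\ell^{-\operatorname{val}x}$. With $\mathfrak D$ denoting the different, set
$$n_v=\frac{[K_v:\mathbb Q_\ell]}{[K:\mathbb Q]},\qquad c_v=\operatorname{val}\mathfrak D_{K_v/\mathbb Q_\ell}+\frac1{\ell-1},\qquad d_v(L,\sigma)=\operatorname{val}\mathfrak D_{K_v\sigma(L)/K_v}\quad(\sigma\in G).$$
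A place $w\mid v$ of $L$ is induced by exactly $[L_w:K_v]$ of the $K$-embeddings of $L$. Transitivity of the different therefore gives
$$\log\frac{\operatorname{rd}(L)}{\operatorname{rd}(K)}=\sum_v n_v\log\ell_v\int_G d_v(L,\sigma)\,d\sigma.\tag{1}$$

We also use the standard inequalities
$$\operatorname{rd}(LL')\le\operatorname{rd}(L)\operatorname{rd}(L'),\qquad \sum_{\ell\mid N}\frac{\log\ell}{\ell-1}\le\log\log 3N+O(1).\tag{2}$$
The first holds because local rings of integers are monogenic. The second follows from Mertens' estimate.

### 2.2. Known results

Write $T_\ell A$ for the Tate module, $V_\ell A=T_\ell A\otimes\mathbb Q_\ell$, and $h_F$ for the stable Faltings height.

**Theorem 2.1 (Faltings [Fa]).**

(a) *The $G$-module $V_\ell A$ is semisimple, with commutant $\operatorname{End}_K(A)\otimes\mathbb Q_\ell$.*

(b) *The number $\Delta(A)=\sup_B\,(h_F(B)-h_F(A))$, where $B$ runs over the abelian varieties $K$-isogenous to $A$, is finite.*

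(c) *Let $A$ be semistable and let $f:A\to B$ be a $K$-isogeny. Let $e_v(f)$ be the valuation at $v$ of the determinant of $f$ on the Lie algebras of the Néron models. Then*
$$h_F(B)-h_F(A)=\tfrac12\log\deg f-\sum_v n_v\,e_v(f)\log\ell_v.$$

**Theorem 2.2 (Masser–Wüstholz [MW]).** *For every $d$ there is $\ell_0(A/K,d)$ with the following property. If $[K':K]\le d$ and $\ell>\ell_0$, then $A[\ell]$ is a semisimple $\operatorname{Gal}(\overline K/K')$-module with commutant $\operatorname{End}_{K'}(A)\otimes\mathbb F_\ell$.*

**Theorem 2.3 (Fontaine [Fo1], [Fo2]).** *Let $F=K_v$, let $\mathcal O$ be the ring of integers of $\overline F$, and let $\Omega=\Omega^1_{\mathcal O/\mathcal O_F}$.*

(a) *The $\mathcal O$-module $\Omega$ is isomorphic to $\overline F/\mathcal O$. If $\zeta$ is a root of unity of order $\ell^n$ and $n\ge c_v$, the annihilator of $d\zeta/\zeta$ is $\{a:\operatorname{val}a\ge n-c_v\}$.*

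(b) *If $F'$ is generated over $F$ by the points of a finite flat commutative $\mathcal O_F$-group scheme killed by $\ell^n$, then $\operatorname{val}\mathfrak D_{F'/F}<n+1/(\ell-1)$.*

### 2.3. Reductions

In Proposition 1.5 and Theorems 1.6 and 1.7 we may replace $K$ by a finite extension $K'$. Indeed $\operatorname{rd}(LK')\ll\operatorname{rd}(L)$ by (2), and the torsion subgroup of $A(K')/A(K)$ is finite. We may also replace $A$ by an isogenous variety, since this changes the orders in question by bounded factors.

**Convention.** Until the proof of Corollary 1.8, we assume that:

- $A=\prod A_i$ is a product of geometrically simple semistable varieties, with repetitions allowed;
- all endomorphisms of $A$ are defined over $K$;
- $K$ contains a normal closure of each $Z_i$, and $\mathcal O_{Z_i}\subset\operatorname{End}(A_i)$.

Suppose for the rest of this section that $A$ is simple, and drop the index $i$. Let $\lambda\mid\ell$ be a prime of $Z$, with idempotent $e_\lambda\in\mathcal O_Z\otimes\mathbb Z_\ell$. Call a place $v\mid\ell$ *active for $\lambda$* if $e_\lambda(\operatorname{Lie}(A)\otimes_KK_v)\ne0$.

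**Lemma 2.4.** *We have $\sum_{v\ \rm active}n_v\ge1/\beta(A)$, with equality if $\ell$ splits completely in $K$.*

*Proof.* Fix $\theta:Z\to\overline{\mathbb Q}_\ell$ inducing $\lambda$. An embedding $\iota:K\to\overline{\mathbb Q}_\ell$ induces an active place whenever $\theta=\iota\tau$ for one of the $m$ embeddings $\tau:Z\to K$ occurring in $\operatorname{Lie}(A)$. Each $\tau$ accounts for $[K:\mathbb Q]/[Z:\mathbb Q]$ embeddings $\iota$, and different $\tau$ give disjoint sets. This proves the inequality. If $\ell$ splits completely, then $\theta$ is the only embedding inducing $\lambda$, so we have counted all the active places. ∎

## 3. Proof of Proposition 1.5

Fix a prime $\ell$ that splits completely in $K$ and above which $A$ has good reduction. Let $L_n=K(A[\ell^n])$.

Away from $\ell$, this extension is ramified only at places of bad reduction. There it is tame, by semistability, so these places contribute $O(1)$ to (1). By Theorem 2.3(b), the places above $\ell$ contribute at most $(n+1)\log\ell$. Hence $\operatorname{rd}(L_n)\ll\ell^n$. Since $|A(L_n)_{\rm tors}|\ge\ell^{2gn}$, we obtain $\delta(A)\ge2g$.

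Now choose $i$ with $\beta(A_i)=\beta(A)$, and a prime $\lambda\mid\ell$ of $Z_i$. Put $L_n'=K(A_i[\lambda^n])\subset L_n$. If $v\mid\ell$ is not active for $\lambda$, the $\lambda$-part of the $\ell$-divisible group of $A_i$ at $v$ has dimension zero. It is then étale, so $L'_n/K$ is unramified at $v$.

By Lemma 2.4, it follows that $\operatorname{rd}(L'_n)\ll\ell^{n/\beta(A)}$. As $A(L'_n)$ contains a point of order $\ell^n$, we obtain $\delta_1(A)\ge\beta(A)$. ∎

## 4. Local preliminaries

Fix $v\mid\ell$ and keep the notation of Theorem 2.3. Let $C$ be the completion of $\overline F$, and let $\mathcal A/\mathcal O_F$ be the Néron model. Put
$$T=T_\ell A,\qquad V=V_\ell A,\qquad\mathfrak g_A=\operatorname{Lie}(\mathcal A)\otimes\mathcal O_C.$$
Identify $A[\ell^\infty]$ with $V/T$, and give $\operatorname{Lie}(A)\otimes C$ the norm $\|\cdot\|$ with unit ball $\mathfrak g_A$.

The next statement is essentially contained in [Fo1]. We include a proof because we need the exact constant in (c).

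**Proposition 4.1.** *There are a $\mathbb Q_\ell$-linear map $\varphi_v:V\to\operatorname{Lie}(A)\otimes C$ and an integer $r_v\ge0$, equal to $0$ if $A$ has good reduction at $v$, with the following properties.*

(a) *The map $\varphi_v$ is functorial for homomorphisms of semistable abelian varieties over $F$.*

(b) *Suppose that the class of $x\in V$ in $A[\ell^\infty]$ is $P'-P''$, where $P'\in A(F')$ and $P''\in A(F'')$ for finite extensions $F',F''$ of $F$. Then*
$$\log_\ell\|\varphi_v(x)\|\le r_v+\max(\operatorname{val}\mathfrak D_{F'/F},\ \operatorname{val}\mathfrak D_{F''/F}).$$

(c) *The $\mathcal O_C$-span of $\varphi_v(T)$ contains $\varpi\mathfrak g_A$, where $\operatorname{val}\varpi=c_v$.*

*Proof.* Identify $\Omega$ with $C/\mathcal O_C$. Its Tate module is then $\mathcal O_C$, an element $u$ corresponding to the sequence $(\ell^{-n}u\bmod\mathcal O_C)_n$.

Let $\omega_1,\dots,\omega_g$ be a basis of the invariant forms on $\mathcal A$. The Néron model is quasi-projective, so it is open in a proper flat model $\mathcal X$ of $A$. For $r$ large, the forms $\ell^r\omega_i$ extend to sections $\tilde\omega_i$ of $\Omega^1_{\mathcal X/\mathcal O_F}$. A point $P\in A(\overline F)=\mathcal X(\mathcal O)$ then gives elements $P^*\tilde\omega_i\in\Omega$.

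Consider the closure in $\mathcal X^3$ of the graph of the addition law. On it, the form $p_3^*\tilde\omega_i-p_1^*\tilde\omega_i-p_2^*\tilde\omega_i$ vanishes on the generic fibre, and so is killed by a power of $\ell$. After increasing $r$, the maps $P\mapsto P^*\tilde\omega_i$ are therefore additive. Let $r_v$ be this $r$. In the case of good reduction, take $\mathcal X=\mathcal A$ and $r_v=0$. For $y=(y_n)\in T$, define $\varphi_v(y)$ by
$$\langle\omega_i,\varphi_v(y)\rangle=\ell^{-r_v}(y_n^*\tilde\omega_i)_n\in C.$$

(a) Apply the same argument to the closure of the graph of a homomorphism. The required identity holds after multiplication by a power of $\ell$, and hence holds, since $C$ is torsion-free.

(b) The class of $\ell^{r_v}\langle\omega_i,\varphi_v(x)\rangle$ in $C/\mathcal O_C$ is $P'^*\tilde\omega_i-P''^*\tilde\omega_i$. The first term comes from $\Omega^1_{\mathcal O_{F'}/\mathcal O_F}$, which is killed by $\mathfrak D_{F'/F}$. Likewise the second is killed by $\mathfrak D_{F''/F}$.

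(c) By semistability, the finite parts of the $\mathcal A^0[\ell^n]$ form an $\ell$-divisible group $\mathcal G$ over $\mathcal O_F$ with the same Lie algebra as $\mathcal A$ [SGA7, IX]. Let $h$ be its height and $\mathcal G'$ its Cartier dual, which has dimension $h-g$. Pulling back invariant forms gives maps
$$\varphi:T\mathcal G\to\mathfrak g_A,\qquad\varphi':T\mathcal G'\to\operatorname{Lie}(\mathcal G')\otimes\mathcal O_C,$$
of which the first is the restriction of $\varphi_v$.

An element $y\in T\mathcal G'$ is a homomorphism $\mathcal G_{\mathcal O_C}\to\mu_{\ell^\infty}$. Let $\eta'(y)\in\omega_{\mathcal G}\otimes\mathcal O_C$ be the pullback of $dt/t$. Define $\eta(x)\in\omega_{\mathcal G'}\otimes\mathcal O_C$ for $x\in T\mathcal G$ in the same way.

Let $b_n:\mathcal G[\ell^n]\times\mathcal G'[\ell^n]\to\mathbb G_m$ be the Cartier pairing. Write $db_n/b_n$ as the sum of its two partial differentials and pull it back by $(x_n,y_n)$. In the limit this gives
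$$\big(d\log b_n(x_n,y_n)\big)_n=\langle\eta'(y),\varphi(x)\rangle+\langle\eta(x),\varphi'(y)\rangle .$$
By Theorem 2.3(a), the left side is $\varpi$ times a perfect $\mathbb Z_\ell$-valued pairing, with $\operatorname{val}\varpi=c_v$.

Let $\Psi$ and $\Psi'$ be the $h\times h$ matrices over $\mathcal O_C$ of $(\varphi,\eta)$ and $(\eta',\varphi')$, in dual bases. The identity says that ${}^t\Psi'\,\Psi=\varpi I$. Hence $\Psi\,{}^t\Psi'=\varpi I$, so the cokernel of $\Psi$ is killed by $\varpi$. Projecting to $\mathfrak g_A$ proves (c). ∎

## 5. Galois preliminaries

The first lemma is used for Theorem 1.6, and the rest of the section for Theorem 1.7.

**Lemma 5.1.** *Let $\psi$ be a $G$-invariant real function on the subgroups of $A[N]$. Suppose that it is submodular, that is,*
$$\psi(H+H')+\psi(H\cap H')\le\psi(H)+\psi(H').$$
*Then $\psi$ attains its minimum at a $G$-stable subgroup.*

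*Proof.* By submodularity, the sum of two minimisers is a minimiser. The sum of all the minimisers is therefore a minimiser, and it is $G$-stable. ∎

**Lemma 5.2.** *Let $k$ be $\mathbb F_\ell$ or $\mathbb Q_\ell$, let $S$ be a $k$-algebra of dimension at most $n$, and let $\rho:G\to S^\times$ be a continuous homomorphism. Let $0<\varepsilon<1$. Suppose that $\rho^{-1}(U)$ has measure at least $\varepsilon$ for some proper subspace $U\subset S$. Then $G$ has an open subgroup, of index bounded in terms of $n$ and $\varepsilon$ only, whose image does not span $S$.*

*Proof.* Write $\mu(W)$ for the measure of $\rho^{-1}(W)$. Put $\varepsilon_0=\varepsilon$ and $\varepsilon_{j+1}=\varepsilon_j^2/8$. Choose a chain of subspaces $U=U_0\supsetneq\dots\supsetneq U_j$ with $\mu(U_i)\ge\varepsilon_i$ that cannot be extended. Then $j\le n$, and every proper subspace of $W=U_j$ has measure less than $\varepsilon_{j+1}$.

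Suppose that $W$ has $t=\lceil2/\varepsilon_j\rceil$ distinct translates $\rho(\sigma)W$. Since $t\le3/\varepsilon_j$, their union has measure at least
$$t\varepsilon_j-\tfrac12t^2\varepsilon_{j+1}\ge2-\tfrac9{16}>1,$$
which is absurd. So the stabiliser $G'$ of $W$ is open, of index at most $3/\varepsilon_n$. Finally $W$ contains some $u\in\rho(G)$, and $\rho(G')$ lies in the proper subspace $Wu^{-1}$. ∎

Let $R_\ell$ be the $\mathbb Z_\ell$-span of the image of $G$ in $\operatorname{End}(T_\ell A)$.

**Proposition 5.3.** *Let $0<\varepsilon<1$. There are integers $b_\ell\ge0$, almost all zero, with the following property. For every $v\mid\ell$ and $x\in T_\ell A$, the inequality*
$$\|\varphi_v(\sigma x)\|\ge\ell^{-b_\ell}\max_{y\in R_\ell}\|\varphi_v(yx)\|$$
*holds for all $\sigma\in G$ outside a set of measure at most $\varepsilon$.*

*Proof.* For a surjective linear form $f:R_\ell\to\mathbb Z_\ell$, let $\mu_b(f)$ be the measure of $\{\sigma:\ell^{b+1}\mid f(\sigma)\}$. We first find $b_\ell$ such that $\mu_{b_\ell}(f)\le\varepsilon$ for all such $f$.

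*Arbitrary $\ell$.* All endomorphisms of $A$ are defined over $K$. By Theorem 2.1(a) and the double commutant theorem, every open subgroup of $G$ therefore spans $R_\ell\otimes\mathbb Q_\ell$. Lemma 5.2 shows that $\{\sigma:f(\sigma)=0\}$ has measure zero. The functions $\mu_b$ are continuous on the compact set of surjective forms and decrease pointwise to $0$. By Dini's theorem they converge uniformly, which gives $b_\ell$.

*Large $\ell$.* Let $d$ be the index bound of Lemma 5.2 for $n=4g^2$, and take $\ell>\ell_0(A/K,d)$. By Theorem 2.2, any open subgroup of index at most $d$ spans, in $\operatorname{End}(A[\ell])$, the commutant of $\operatorname{End}(A)$. This commutant has dimension at least $\operatorname{rank}R_\ell$, because the commutant of $\operatorname{End}(A)$ in $\operatorname{End}(T_\ell A)$ is saturated and contains $R_\ell$. Hence such a subgroup spans $R_\ell/\ell R_\ell$. By Lemma 5.2, we may take $b_\ell=0$.

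Now let $M$ be the maximum in the statement. We may assume $M>0$. Put
$$U=\{y\in R_\ell:\ \|\varphi_v(yx)\|<\ell^{-b_\ell}M\}.$$
This submodule contains $\ell^{b_\ell+1}R_\ell$ but not $\ell^{b_\ell}R_\ell$. So $R_\ell/U$ surjects onto $\mathbb Z/\ell^{b_\ell+1}\mathbb Z$. Lift this surjection to a form $f$. The exceptional set then has measure at most $\mu_{b_\ell}(f)\le\varepsilon$. ∎

## 6. Proof of Theorem 1.6

### 6.1. A submodular function

Any two finitely generated $\mathcal O_C$-lattices in $C^g$ admit a common diagonal basis. For $\mathfrak a\subset\mathfrak b$, write $\mathfrak b/\mathfrak a\simeq\bigoplus_{i=1}^g\mathcal O_C/a_i$ and put $[\mathfrak b:\mathfrak a]=\sum\operatorname{val}a_i$. This index is additive in chains, and for any two lattices $[\mathfrak a+\mathfrak b:\mathfrak a]=[\mathfrak b:\mathfrak a\cap\mathfrak b]$.

Let $H\subset A(\overline K)$ be a finite subgroup and let $v\mid\ell$. Denote by $T_H\subset V_\ell A$ the inverse image of $H[\ell^\infty]$. Define
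$$\mathfrak g_v(H)=\mathfrak g_A+\ell^{r_v}\mathcal O_C\varphi_v(T_H),\qquad\Lambda_v(H)=[\mathfrak g_v(H):\mathfrak g_A],$$
$$\Lambda(H)=\sum_vn_v\log\ell_v\int_G\Lambda_v(\sigma H)\,d\sigma.$$
Proposition 4.1(b) gives $\ell^{r_v}\varphi_v(T_\ell A)\subset\mathfrak g_A$, so only places dividing $|H|$ contribute.

The function $\Lambda$ is $G$-invariant by construction. It is submodular because
$$\mathfrak g_v(H+H')=\mathfrak g_v(H)+\mathfrak g_v(H'),\qquad\mathfrak g_v(H\cap H')\subset\mathfrak g_v(H)\cap\mathfrak g_v(H').$$

**Lemma 6.1.** *If $H\subset A(L)_{\rm tors}$ is generated by $s$ elements, then*
$$\Lambda(H)\le\min(s,g)\log\frac{\operatorname{rd}(L)}{\operatorname{rd}(K)}.$$

*Proof.* The module $\mathfrak g_v(\sigma H)/\mathfrak g_A$ has at most $\min(s,g)$ non-zero cyclic factors. By Proposition 4.1(b) with $P''=0$, it is killed by an element of valuation $d_v(L,\sigma)$. So $\Lambda_v(\sigma H)\le\min(s,g)\,d_v(L,\sigma)$, and we conclude by (1). ∎

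### 6.2. The lower bound

Put
$$C_0=\Delta(A)+g\log\operatorname{rd}(K)+g\sum_vn_vr_v\log\ell_v .$$

**Proposition 6.2.** *For every finite subgroup $H\subset A(\overline K)$,*
$$\Lambda(H)\ge\tfrac12\log|H|-g\sum_{\ell\,\mid\,|H|}\frac{\log\ell}{\ell-1}-C_0.$$

*Proof.* Let $N=|H|$. For subgroups of $A[N]$ we have $|M+M'|\,|M\cap M'|=|M|\,|M'|$. Hence
$$\psi(M)=\Lambda(M)-\tfrac12\log|M|$$
is submodular and $G$-invariant. By Lemma 5.1, there is a $G$-stable $M\subset A[N]$ with $\psi(H)\ge\psi(M)$.

The isogeny $f:A\to B=A/M$ is defined over $K$. Fix $v\mid\ell$ with $\ell\mid N$. Use $f$ to identify the rational Tate modules of $A$ and $B$, and also their Lie algebras. Then
$$T_M=T_\ell B,\qquad\mathfrak g_A\subset\mathfrak g_B,\qquad[\mathfrak g_B:\mathfrak g_A]=e_v(f).$$
By Proposition 4.1(a), the maps $\varphi_v$ for $A$ and for $B$ coincide. Proposition 4.1(c), applied to $B$, gives
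$$\mathfrak g_v(M)\supset\mathfrak g_A+\ell^{r_v}\varpi\,\mathfrak g_B ,$$
where $r_v$ is still the integer attached to $A$. The lattice on the right has index at most $g(r_v+c_v)$ in $\mathfrak g_B$. Therefore
$$\Lambda_v(M)\ge e_v(f)-g(r_v+c_v).$$

We have $e_v(f)=0$ for $v\nmid N$, and $\sigma M=M$ for all $\sigma$. Summing over $v$ and using Theorem 2.1(c), we find
$$\psi(M)\ge h_F(A)-h_F(B)-g\sum_{v\mid N}n_v(r_v+c_v)\log\ell_v\ \ge\ -C_0-g\sum_{\ell\mid N}\frac{\log\ell}{\ell-1}.\qquad∎$$

### 6.3. Conclusion

Lemma 6.1, Proposition 6.2 and (2) give
$$\log|H|\le2\min(s,g)\log\operatorname{rd}(L)+2g\log\log(3|H|)+O(1).$$
In particular $\log(3|H|)\ll\log(3\operatorname{rd}(L))$. Substituting this in the middle term yields the bound of Theorem 1.6. Together with Proposition 1.5, it gives $\delta(A)=2g$. ∎

## 7. Proof of Theorem 1.7 and of Corollary 1.8

### 7.1. One prime and one simple factor

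In this subsection $A$ is simple. For a prime $\lambda\mid\ell$ of $Z$, put $T_\lambda=e_\lambda T_\ell A$.

**Lemma 7.1.** *There are integers $a_\ell\ge0$, almost all zero, such that for every $\lambda\mid\ell$, every $x\in T_\lambda\smallsetminus\ell T_\lambda$ and every $v$ active for $\lambda$,*
$$\max_{y\in R_\ell}\|\varphi_v(yx)\|\ge\ell^{-a_\ell-c_v}.$$

*Proof.* Let $S$ be the algebra generated by the two commuting algebras $R_\ell$ and $E=\operatorname{End}(A)\otimes\mathbb Z_\ell$. By Theorem 2.1(a), the $G$-module $T_\lambda\otimes\mathbb Q_\ell$ is semisimple with simple commutant. It is therefore an irreducible $S\otimes\mathbb Q_\ell$-module, and $Sx$ is a lattice in it.

By Nakayama's lemma, $Sx$ is a locally constant function of $x$. As $T_\lambda\smallsetminus\ell T_\lambda$ is compact, there is an $a_\ell$ with $Sx\supset\ell^{a_\ell}T_\lambda$ for all $x$ and $\lambda$. For large $\ell$ the algebra $e_\lambda(E/\ell E)$ is simple, so Theorem 2.2 shows in the same way that $T_\lambda/\ell T_\lambda$ is irreducible under $S$. We may then take $a_\ell=0$.

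The algebra $E$ preserves $\mathfrak g_A$ and commutes with $\varphi_v$. Hence $\|\varphi_v\|$ has the same maximum on $R_\ell x$ as on $Sx$. By Proposition 4.1(c), the span of $\varphi_v(T_\lambda)$ contains $\varpi e_\lambda\mathfrak g_A$. Since $v$ is active, $e_\lambda\mathfrak g_A$ is a non-zero direct summand of $\mathfrak g_A$. So the maximum of $\|\varphi_v\|$ on $T_\lambda$ is at least $\ell^{-c_v}$. ∎

**Proposition 7.2.** *Let $0<\varepsilon<1/2$. There are numbers $t_\ell\ge0$, equal to $1/(\ell-1)$ for almost all $\ell$, with the following property. If $A(L)/A(K)$ has an element of order $\ell^n$, then*
$$\sum_{v\mid\ell}n_v\int_Gd_v(L,\sigma)\,d\sigma\ \ge\ \frac{1-\sqrt{2\varepsilon}}{\beta(A)}\,\max(0,n-t_\ell).$$

*Proof.* Every torsion class of $A(\overline K)/A(K)$ has a representative of bounded Néron–Tate height, since $A(K)$ is cocompact in $A(K)\otimes\mathbb R$. By Northcott's theorem, only finitely many of these classes have degree at most $1/\varepsilon$ over $K$. So there are integers $k_\ell\ge0$, almost all zero, such that every class of order $\ell^{k_\ell+1}$ has degree greater than $1/\varepsilon$. Put
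$$t_\ell=a_\ell+b_\ell+k_\ell+\max_{v\mid\ell}(r_v+c_v).$$
This equals $1/(\ell-1)$ for almost all $\ell$. We may assume that $n>t_\ell$.

Let $P\in A(L)$ have order $\ell^n$ modulo $A(K)$. Some $\lambda$-component of its class has the same order. Replace $P$ by its image under an element of $\mathcal O_Z$ congruent to $e_\lambda$ modulo $\ell^n$. Then all the points
$$Q_\tau=\tau P-P\qquad(\tau\in G)$$
lie in $e_\lambda A[\ell^n]$.

The point $\ell^{n-k_\ell-1}P$ has degree greater than $1/\varepsilon$, so its stabiliser has measure less than $\varepsilon$. For $\tau$ outside this stabiliser, $Q_\tau$ has order $\ell^{n'}$ with $n'\ge n-k_\ell$. It is thus the class of $\ell^{-n'}x$ for some $x\in T_\lambda\smallsetminus\ell T_\lambda$.

Fix such a $\tau$ and a place $v$ active for $\lambda$. By Proposition 5.3 and Lemma 7.1, for $\sigma$ outside a set of measure at most $\varepsilon$ we have
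$$\log_\ell\|\varphi_v(\ell^{-n'}\sigma x)\|\ge n-k_\ell-a_\ell-b_\ell-c_v.$$
The class of $\ell^{-n'}\sigma x$ is $\sigma\tau P-\sigma P$. Proposition 4.1(b) therefore gives
$$\max\big(d_v(L,\sigma),\,d_v(L,\sigma\tau)\big)\ge n-t_\ell.\tag{3}$$

Thus (3) fails on a set of pairs $(\sigma,\tau)$ of measure at most $2\varepsilon$. Let $p$ be the measure of $\{\sigma:d_v(L,\sigma)<n-t_\ell\}$. The map $(\sigma,\tau)\mapsto(\sigma,\sigma\tau)$ preserves the measure on $G^2$, so (3) fails on a set of measure exactly $p^2$. Hence $p\le\sqrt{2\varepsilon}$, and
$$\int_Gd_v(L,\sigma)\,d\sigma\ge(1-\sqrt{2\varepsilon})(n-t_\ell).$$
Summing over the active places and applying Lemma 2.4 finishes the proof. ∎

### 7.2. Proof of Theorem 1.7

Return to $A=\prod A_i$, and let $P\in A(L)$ have order $N=\prod\ell^{\nu_\ell}$ modulo $A(K)$. For each $\ell\mid N$, one of the groups $A_i(L)/A_i(K)$ has an element of order $\ell^{\nu_\ell}$. Apply Proposition 7.2 to that factor, taking for $t_\ell$ the largest of the numbers attached to the $A_i$. Since $\beta(A_i)\le\beta(A)$, formulas (1) and (2) give
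$$\log\operatorname{rd}(L)\ \ge\ \frac{1-\sqrt{2\varepsilon}}{\beta(A)}\sum_{\ell\mid N}(\nu_\ell-t_\ell)\log\ell\ \ge\ \frac{1-\sqrt{2\varepsilon}}{\beta(A)}\big(\log N-\log\log3N-O_\varepsilon(1)\big).$$
As $\varepsilon$ is arbitrary, this is the required bound.

The order of a torsion point is at most $|A(K)_{\rm tors}|$ times its order modulo $A(K)$. So $\delta_1(A)\le\beta(A)$, and Proposition 1.5 gives equality. ∎

### 7.3. Proof of Corollary 1.8

The two theorems now hold for an arbitrary $A/K$, so we drop the convention of §2.3. By Theorem 1.6, $A(\mathcal F)_{\rm tors}$ is finite.

Let $\Gamma\subset A(\mathcal F)$ be a subgroup of finite rank. Choose a number field $K'$ with $K\subset K'\subset\mathcal F$ over which a maximal independent subset of $\Gamma$ is defined. Every element of $\Gamma$ has finite order modulo $A(K')$. By Theorem 1.7 applied over $K'$, these orders are bounded. Hence $N\Gamma\subset A(K')$ for some $N\ge1$, and $\Gamma$ is finitely generated.

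Thus $A(\mathcal F)/A(\mathcal F)_{\rm tors}$ is a countable torsion-free abelian group whose subgroups of finite rank are finitely generated. By Pontryagin's criterion it is free, and the torsion subgroup is then a direct summand. ∎
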